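\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
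\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\PR}{\operatorname{Pr}^{\mathrm{L}}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\per}{[\beta^{\pm1}]}
\newcommand{\eps}{\varepsilon}

\title{Cartan's Formula and Semisimplicity\\ for Fully Dualizable Higher Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hochschild calculus for the higher analogues of smooth proper dg categories, that is, for fully dualizable linear $(\infty,n)$-categories with $n\ge2$. We work in characteristic zero and allow $\ZZ/2$-gradings. Using the cobordism hypothesis, and under a compact generation assumption, we prove that their Hochschild cohomology is a finite product of copies of the base. We also prove that the Drinfeld centre of a fully dualizable $\ZZ/2$-graded monoidal dg category is finite semisimple. It follows that fully extended four-dimensional field theories with such values cannot detect exotic smooth structures. It also follows that the Rozansky--Witten theory of a projective variety of positive dimension does not extend to the point in any target that admits base change.
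\end{abstract}

\section{Introduction}

Let $M$ be a compact complex manifold and $v$ a holomorphic vector field on $M$. Cartan's formula $L_v=[\mathrm{d},i_v]$ expresses the Lie derivative through the contraction and the de Rham differential. If $M$ is K\"ahler, then $\mathrm{d}$ vanishes on Hodge cohomology, and therefore so does $L_v$. For a family of manifolds, the same formula applied to the Kodaira--Spencer class gives the Gauss--Manin connection and the period map.

In noncommutative geometry a compact manifold is replaced by a smooth proper dg category. Multivector fields and forms are replaced by Hochschild cohomology and homology \cite{Ge,KS}. Iwanari \cite{Iw} constructed the calculus of this pair for stable $\infty$-categories in a Morita invariant way, with period maps as the intended application. He proposed extending the method to $(\infty,n)$-categories, whose deformation theory he has since related to higher Hochschild cohomology \cite{Iw2}. For such categories the counterpart of ``smooth and proper'' is ``fully dualizable''. One is led to ask what the Hochschild calculus of a fully dualizable higher category looks like, and whether it has periods.

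By the cobordism hypothesis \cite{Lu}, this is also a question about fully extended topological field theories of dimension $d=n+1\ge3$. When the values are built from abelian categories, such theories tend to be semisimple and rigid; see \cite{BDSV,DSS,DS} and Ocneanu rigidity \cite{ENO}. Reutter \cite{Re} showed that semisimple four-dimensional theories cannot detect exotic smooth structures. This has prompted a search for non-semisimple theories with the same finiteness properties (see, e.g., \cite{GL}). The standard candidates are derived and only $\ZZ/2$-graded. For example, Rozansky--Witten theory should assign to the circle the $2$-periodic derived category of a holomorphic symplectic manifold \cite{KRS}.

In this paper we show that derived and $\ZZ/2$-graded values do not escape semisimplicity, and that the reason is Cartan's formula. Let $k$ be an algebraically closed field of characteristic zero, and let $K=k\per$ with $\beta$ of degree $2$. Thus $K$-linear stable $\infty$-categories are $\ZZ/2$-graded dg categories. A \emph{linear target} is a higher category of linear objects that admits base change, for instance the Morita $3$-category of monoidal dg categories (Definition~\ref{target}). We write $Z_\cX$ for the framed field theory of a fully dualizable object $\cX$.

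\begin{Theorem}\label{main1}
Let $\CC$ be a linear target of dimension $3$, and let $\cX\in\CC(K)$ be fully dualizable. Suppose that the values of $Z_\cX$ on framed circles are compactly generated. Then these categories are finite semisimple, and $\pi_*\HH^\bullet(\cX)\cong K^r$ as a graded algebra, for some $r\ge0$.

In particular, if a small $\ZZ/2$-graded monoidal dg category is fully dualizable in the Morita $3$-category of small monoidal dg categories, then its Drinfeld centre is finite semisimple.
\end{Theorem}

\begin{Theorem}\label{main2}
Let $\CC$ be a linear target of dimension $d\ge3$, and let $\cX\in\CC(K)$ be fully dualizable. Suppose that the values of $Z_\cX$ on closed $(d-2)$-manifolds are compactly generated. Then $\pi_*\HH^\bullet(\cX)\cong K^r$ for some $r\ge0$.
\end{Theorem}

So the complex that should carry Kodaira--Spencer classes and period maps consists of locally constant scalars. This is a derived form of Ocneanu rigidity. The bound $d\ge3$ is sharp, since every smooth proper variety gives a fully dualizable object for $d=2$.

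\begin{Theorem}\label{main3}
Let $\CC$ be a linear target of dimension $4$. Let $Z$ be a fully extended oriented field theory with values in $\CC(K)$ whose value on the torus is compactly generated. If two closed oriented smooth $4$-manifolds $M$ and $M'$ are homeomorphic by an orientation preserving map, then $Z(M)=Z(M')$.
\end{Theorem}

Theorem~\ref{main1} also shows that the $2$-periodic derived category of a smooth projective variety of positive dimension is never of the form $Z_\cX(S^1)$ (Corollary~\ref{RW}). Affine Rozansky--Witten models were known not to be $3$-dualizable because their targets are not compact \cite{BCR}. Our result shows that passing to a projective target does not help.

We point out the scope of these statements.
\begin{itemize}\itemsep=0pt
\item We assume no t-structure, connectivity, rigidity or unitarity. Compact generation is automatic for the Morita theory of small categories.
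\item We use the cobordism hypothesis as stated in Theorem~\ref{CH}. Its proof is outlined in \cite{Lu}; see also \cite{GP}. Sections~\ref{frobsec}--\ref{scalesec} do not depend on it.
\item We use base change in an essential way. We make no claim about a target that is defined over $K$ only.
\item A monoidal category representing $\cX$ need not itself be semisimple. For instance, the endofunctors of any nonzero smooth proper category form a Morita trivial monoidal category. We do not classify the objects $\cX$.
\end{itemize}

The arithmetic part of the proof descends from Kaledin's proof of Hodge-to-de Rham degeneration \cite{Ka}, in the form given by Mathew \cite{Ma} using \cite{NS}. Mathew also records that a lift to the sphere spectrum simplifies the argument. The equivariant $p$-fold contraction that we use, and its relation to the Frobenius, are studied by Chen \cite{Ch} and Rezchikov \cite{Rez}. The passage from semisimplicity to $4$-manifolds is Reutter's argument \cite{Re,RS}.

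\section{Strategy and organization}

{\bf 2.1.} We outline the proof of Theorem~\ref{main1}. Let $\cA$ be the value of $Z_\cX$ on a circle. It is smooth and proper. Since $\pi_1SO(3)=\ZZ/2$, its Serre functor $S$ comes with an equivalence $\omega\colon\id\simeq S^2$. In the periodic setting this says little, because the category of a K3 surface has such an equivalence too.

The dimension of a K3 surface reappears when we rescale $\beta$: the category does not change, but $\omega$ is multiplied by a power of the scaling factor. We therefore consider the Kodaira--Spencer class $\ks(\cA,\omega)$ of the pair along the vector field $\beta\partial_\beta$. The proof has three steps.
\begin{enumerate}\itemsep=0pt
\item The category $\cA$ is a twisted Hochschild homology of $\cX$. Cartan's formula, one categorical level higher than usual, writes $2\ks(\cA,\omega)$ as the bracket of a contraction with the rotation of the circle.
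\item Such a bracket is a Lie derivative on $\cA$. As on a K\"ahler manifold, it vanishes. We prove this by reduction modulo $p$, using the fact that the Frobenius kills infinitesimal deformations. Hence $\ks(\cA,\omega)=0$.
\item If $\ks(\cA,\omega)=0$, rescaling defines weights on $\HH^\bullet(\cA)$. Serre duality makes them symmetric about $0$, and the Frobenius makes them nonnegative. So they vanish, and this forces $\cA$ to be semisimple.
\end{enumerate}

{\bf 2.2.} Section~\ref{NC} fixes notation. Section~\ref{frobsec} proves a Cartier isomorphism for periodic categories with coefficients. Steps 2 and 3 are carried out in Sections~\ref{liesec} and~\ref{scalesec}. Section~\ref{cartansec} contains step 1 and the proof of Theorem~\ref{main1}. Section~\ref{highersec} proves Theorems~\ref{main2} and~\ref{main3}.

\section{Notation and convention}\label{NC}

We use the language of \cite{HA} and homological gradings.
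\begin{itemize}\itemsep=0pt
\item For a commutative ring $\Lambda$, we regard $\Lambda\per$ as a commutative dg algebra with zero differential, and so as an $\mathbf{E}_\infty$-ring. The rank $\rk$ of a graded free module counts both even and odd generators.
\item $D=\Sph\oplus\Sigma^3\Sph$ is the trivial square-zero extension of the sphere spectrum. For an $\mathbf{E}_\infty$-ring $R$ we put $R[\eps]=R\otimes D$, so $\eps$ has degree $3$.
\item $\Gamma(Y;M)$ denotes the sections of a local system $M$ on a space $Y$. For a local system of spectra on $S^r$ with fibre $M_0$, there is a fibre sequence $\Gamma(S^r;M)\to M_0\to M_0[1-r]$. We call the second arrow the \emph{Wang map}. It is the obstruction to extending a class to a section, and it satisfies the Leibniz rule for products.
\item $\PR_R$ is the symmetric monoidal $(\infty,2)$-category of presentable stable $R$-linear categories.
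\item $\Sat(R)$ is the space of smooth proper small idempotent-complete stable $R$-linear categories. Ind-completion identifies it with the space of compactly generated fully dualizable objects of $\PR_R$.
\item A $K$-linear category is \emph{finite semisimple} if the homotopy category of its compact objects is semisimple abelian, with finite-dimensional morphism spaces and finitely many simple objects.
\end{itemize}

Every $\cA\in\Sat(R)$ has the form $\Perf(A)$, and its $R$-linear exact endofunctors are the perfect $A$-bimodules. Let $\Hom(\Phi,\Psi)$ be the $R$-module of natural transformations. It is perfect and commutes with base change. Let $S$ be the Serre functor, and put $\HH^\bullet(\cA)=\Hom(\id,\id)$. We use the following standard facts (see \cite[Chapter~11]{SAG} and \cite{To}).
\begin{enumerate}\itemsep=0pt
\item[(S1)] Hochschild homology with coefficients satisfies $\HH_\bullet(\cA,\Phi)\simeq\Hom(\id,S\Phi)$.
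\item[(S2)] The category of endofunctors of $\cA$ has Serre functor $\Phi\mapsto S\Phi S$.
\item[(S3)] The double loop space of $\Sat(R)$ at $\cA$ is the space of units in $\Omega^\infty\HH^\bullet(\cA)$.
\item[(S4)] The functor $\Sat$ commutes with filtered colimits of $\mathbf{E}_\infty$-rings. So do the categories of endofunctors.
\end{enumerate}

\begin{Definition}
A \emph{spin category} over $R$ is a pair $(\cA,\omega)$, where $\cA\in\Sat(R)$ and $\omega\colon\id\to S^2$ is an equivalence. We write $\cP(R)$ for the space of spin categories.
\end{Definition}

For a symmetric monoidal higher category, $\Omega$ denotes the endomorphisms of the unit.

\begin{Definition}\label{target}
A \emph{linear target of dimension $d$} is a functor $R\mapsto\CC(R)$ from $\mathbf{E}_\infty$-algebras over $k$ to symmetric monoidal $(\infty,d)$-categories, together with a natural symmetric monoidal functor $\Omega^{d-2}\CC(R)\to\PR_R$ that is fully faithful on morphism categories.
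\end{Definition}

The basic examples are the Morita $(\infty,d)$-categories of $\mathbf{E}_{d-2}$-monoidal stable $R$-linear categories, either small or presentable \cite{Ha,JS}.

\begin{Theorem}[cobordism hypothesis, {\cite[Theorems~2.4.6 and~2.4.18]{Lu}}]\label{CH}
For a space $X$, let $\Bord_d^{\mathrm{fr}}(X)$ be the $(\infty,d)$-category of framed bordisms with a map to $X$. For any symmetric monoidal $(\infty,d)$-category $\mathcal{C}$, evaluation at points identifies the space of symmetric monoidal functors $\Bord_d^{\mathrm{fr}}(X)\to\mathcal{C}$ with the space of maps from $X$ to the space of fully dualizable objects of $\mathcal{C}$.
\end{Theorem}

For fully dualizable $\cX\in\CC(K)$, the Hochschild cohomology $\HH^\bullet(\cX)$ is the endomorphism algebra of the $(d-1)$-fold iterated identity of $\cX$. Equivalently, it is $Z_\cX(S^{d-1})$ for the framing that bounds a disc. Its product is given by a disc with two smaller discs removed.

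\section{The Frobenius}\label{frobsec}

In this section we assume that $k$ has finite transcendence degree over $\QQ$. By (S4), any finite collection of categorical data is defined over such a field.

\begin{Construction}\label{models}
Choose a transcendence basis $x_1,\dots,x_n$ of $k$. Let $B$ be the free $\mathbf{E}_\infty$-ring on the $x_i$ in degree $0$ and on $\beta$ in degree $2$, so that $\pi_0B=\ZZ[x]$. Let $\Lambda$ run over the subrings of $k$ that are \'etale over $\ZZ[x]$. They form a filtered system with union $k$.

Each $\Lambda$ lifts uniquely to an \'etale $B$-algebra \cite[Section~7.5]{HA}. Let $B_\Lambda$ be the result of inverting $\beta$ in this lift. There are compatible maps $B_\Lambda\to\Lambda\per$. Since $\pi_*B\otimes\QQ=\QQ[x,\beta]$, both systems have colimit $K$. By (S4), finite data over $K$ or $K[\eps]$ are defined over $B_\Lambda$ or $B_\Lambda[\eps]$ for large $\Lambda$.
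\end{Construction}

Fix a homomorphism from $\Lambda$ to a perfect field $\kappa$ of odd characteristic $p$. As $\Lambda$ is smooth over $\ZZ$, we can lift it to $W=W(\kappa)$. Put $T=W\per^{tC_p}$, the Tate construction for the trivial action. Then
\[
\pi_*T=\kappa((\tau))\per,\qquad |\tau|=0.
\]
This is a graded field concentrated in even degrees. Let $\varphi\colon W\per\to T$ be the Tate-valued Frobenius \cite[Section~IV.1]{NS}.

For a small stable category $\cA$ with an endofunctor $\Phi$, the group $C_p$ acts on $\THH(\cA,\Phi^p)$ by cyclic permutation. Applying the Tate diagonal to the terms of the cyclic bar construction gives a natural map
\begin{equation}\label{poly}
\THH(\cA,\Phi)\longrightarrow\THH(\cA,\Phi^p)^{tC_p}.
\end{equation}
It is lax symmetric monoidal in $(\cA,\Phi)$, and for $\Phi=\id$ it is the cyclotomic Frobenius. See \cite[Theorem~6.31]{KMN} and \cite[Section~2]{BHLS}, and \cite{CLMPZ} for spectral categories with several objects.

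\begin{Proposition}\label{cartier}
Let $D'$ be $\Sph$ or $D$. Let $\cA\in\Sat(B_\Lambda\otimes D')$, and let $\Phi$ be an endofunctor of $\cA$. Denote by $(\cA_W,\Phi_W)$ the base change to $W\per\otimes D'$, and by $(\cA_0,\Phi_0)$ the further base change to $W\per$. There is an equivalence of $T$-modules
\[
\big(\HH_\bullet(\cA_0,\Phi_0)\otimes_{W\per,\varphi}T\big)\otimes D'\;\simeq\;\HH_\bullet(\cA_W,\Phi_W^p)^{tC_p}.
\]
It is natural in families of pairs $(\cA,\Phi)$ and in morphisms of endofunctors.
\end{Proposition}

\begin{proof}
Put $B'=B_\Lambda\otimes D'$ and $R=W\per\otimes D'$. Consider the $\mathbf{E}_\infty$-map
\[
\psi\colon\ \THH(B')\to\THH(B')^{tC_p}\to R^{tC_p}=T\otimes D'.
\]
The map \eqref{poly} induces a natural map
\begin{equation}\label{comp}
\THH(\cA,\Phi)\otimes_{\THH(B'),\psi}R^{tC_p}\longrightarrow\HH_\bullet(\cA_W,\Phi_W^p)^{tC_p}.
\end{equation}

We first show that \eqref{comp} is an equivalence. The source is exact in $\Phi$. So is the target, because the cross terms in the $p$-th power of an extension are induced from the trivial group, as in \cite[Proposition~III.1.1]{NS}. Writing $\cA=\Perf(A)$, we may therefore assume that $\Phi$ is the free bimodule $A\otimes_{B'}A$. The map of pairs $(B',A)\to(A,A\otimes_{B'}A)$ given by $a\mapsto a\otimes1$ induces an equivalence on both sides of \eqref{comp}. Since $A$ is perfect over $B'$, exactness reduces us to the pair $(B',B')$. For this pair \eqref{comp} is the identity of $R^{tC_p}$.

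It remains to show that $\psi$ is homotopic to the composite
\[
\THH(B')\to B'\to B_\Lambda\to W\per\xrightarrow{\varphi}T\to T\otimes D'.
\]
Since $\THH(B')=\THH(B_\Lambda)\otimes\THH(D')$, we can treat the two factors separately. On $B_\Lambda$ and on $D'$, the map $\psi$ is given by the Tate-valued Frobenius \cite[Section~IV.2]{NS}.

A map $\THH(B_\Lambda)\to T$ is a loop in the space $\Map(B_\Lambda,T)$ of $\mathbf{E}_\infty$-maps. The components of $\Map(B,T)$ are simply connected, because $B$ is free on even generators and $T$ is even. The map $\Map(B_\Lambda,T)\to\Map(B,T)$ has discrete fibres, because $B_\Lambda$ is a localization of an \'etale $B$-algebra. Hence the loop is constant up to homotopy, and the map factors through $B_\Lambda$.

For the second factor, let $D'=D$ and give $\eps$ weight $1$. Let $G\subset D^{\otimes p}$ be the $\mathbf{E}_\infty$-subring formed by the weights divisible by $p$. The other weights are induced $C_p$-spectra, so $G^{tC_p}\simeq(D^{\otimes p})^{tC_p}$. The multiplication $D^{\otimes p}\to D$ preserves weights, so it carries $G$ to $\Sph$. The Tate-valued Frobenius of $D$ therefore factors through an $\mathbf{E}_\infty$-map $D\to\Sph^{tC_p}$. By naturality for the augmentation $D\to\Sph$, this map is $D\to\Sph\to\Sph^{tC_p}$.

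Finally, $\THH(D)\to D^{tC_p}$ is $S^1$-equivariant. By the universal property of $\THH(D)$, it is determined by its restriction to $D$. So it factors through $\THH(\Sph)=\Sph$.
\end{proof}

\begin{Lemma}\label{smith}
Let $X$ be a perfect $W\per$-module with a $C_p$-action. Then $\rk_TX^{tC_p}\le\rk_{\kappa\per}(X/p)$.
\end{Lemma}

\begin{proof}
Let $h=\rk(X/p)$. The module $(X/p)^{hC_p}$ is $\tau$-complete over $\kappa\per^{hS^1}$, whose homotopy ring is $\kappa[[\tau]]\per$. Its reduction modulo $\tau$ is $\Gamma(S^1/C_p;X/p)$, which has rank at most $2h$. So its homotopy is generated by at most $2h$ elements. Inverting $\tau$ shows that $(X/p)^{tC_p}=X^{tC_p}/p$ has rank at most $2h$. Since $p=0$ in $\pi_*T$, this rank is twice that of $X^{tC_p}$.
\end{proof}

\section{Lie derivatives}\label{liesec}

Let $(\cA,\omega)\in\cP(K)$ and put $H=\HH^\bullet(\cA)$. Let $\cT$ be the fibre of $\cP(K[\eps])\to\cP(K)$ over $(\cA,\omega)$. Let $\cT'$ be the fibre of $\Sat(K[\eps])\to\Sat(K)$ over $\cA$. Both are pointed by the trivial deformation. Forgetting $\omega$ gives a fibre sequence
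\begin{equation}\label{fib}
\cU\to\cT\to\cT',\qquad\text{with}\qquad \cU\simeq\Omega^\infty(H[3])\simeq\Omega^2\cT'.
\end{equation}
Here $x\in H$ corresponds to $(1+\eps x)\omega$ in $\cU$ and, by (S3), to $1+\eps x$ in $\Omega^2\cT'$. All of this is natural in $(\cA,\omega)$. We regard it as a statement about local systems on $\cP(K)$.

\begin{Construction}
Let $Y$ be a finite complex with a map $Y\to\cP(K)$, and put
\[
C_m=\Gamma\big(Y;\Hom(\id,S^{2m})\big),\qquad m\in\ZZ.
\]
Composition of functors makes $\bigoplus_m\pi_*C_m$ a ring. The element $\omega\in\pi_0C_1$ is a unit, and it commutes with $\pi_*C_0$ by the interchange law.

Let $r\ge2$, and let $a$ be a section of $\Omega^r\cT'$ over $Y$. It defines a family $\widetilde{\cA}\colon Y\times S^r\to\Sat(K[\eps])$. This family is the trivial deformation over $Y\times\{*\}$, and modulo $\eps$ it is pulled back from $Y$. Taking sections of $\Hom(\id,S^{2m})$ along $Y$ gives a local system on $S^r$ with fibre $C_m\otimes D$. Its Wang map is $K[\eps]$-linear and vanishes modulo $\eps$. It therefore has the form $\eps L_a$ for an operator $L_a$ on $\pi_*C_m$. We call $L_a$ the \emph{Lie derivative} along $a$.
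\end{Construction}

\begin{Proposition}\label{lie}
We have $L_a=0$ on $\pi_*C_m$ for all $m$.
\end{Proposition}

\begin{proof}
Write $L_a\omega=\omega w$ with $w\in\pi_*C_0$. The Leibniz rule gives
\begin{equation}\label{leib}
L_a(\omega^mx)=\omega^m(m\,wx+L_ax),\qquad x\in\pi_*C_0.
\end{equation}
So it is enough to show that $w=0$ and that $L_a=0$ on $\pi_*C_0$.

We may assume that $k$ has finite transcendence degree. Choose $\Lambda$ so that the family $Y\to\cP(K)$ and the section $a$ are defined over $B_\Lambda$. After enlarging $\Lambda$, the module $\pi_*C_0$ over $\Lambda\per$ is free, say of rank $h$. We may also assume that every nonzero coefficient of $w$ and of $L_a|_{\pi_*C_0}$ is a unit. Choose $\Lambda\to\kappa$ of odd characteristic $p$. It suffices to prove the two vanishing statements over $\kappa$.

Let $m=(1-p)/2$. By (S1) we have $\Hom(\id,S^{2m})=\HH_\bullet(-,S^{-p})$. Hence
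\[
X=\Gamma\big(Y\times S^r;\HH_\bullet(\widetilde{\cA}_W,S^{-p})\big)
\]
carries a $C_p$-action, and it is the fibre of $\eps L_a$ on $C_m\otimes D$. Let $\rho$ be the rank of $L_a$ on $\pi_*C_m\otimes\kappa$. Then $\rk(X/p)=4h-2\rho$.

Now apply Proposition~\ref{cartier} to $\widetilde{\cA}$ with $\Phi=S^{-1}$, and take sections over the finite complex $Y\times S^r$. The left-hand side involves only the reduction of $\widetilde{\cA}$ modulo $\eps$, which is constant along $S^r$. We obtain
\[
X^{tC_p}\simeq\big((C_0\oplus C_0[-r])\otimes_\varphi T\big)\otimes D,
\]
which has rank $4h$. Lemma~\ref{smith} gives $\rho=0$.

Thus the right-hand side of \eqref{leib} vanishes over $\kappa$. Since $m$ is prime to $p$, the case $x=1$ gives $w=0$. Then $L_ax=0$ for all $x$.
\end{proof}

\begin{Corollary}\label{extend}
Let $(\cA,\omega)\in\cP(K)$.
\begin{enumerate}\itemsep=0pt
\item[{\rm(i)}] The sequence $0\to\pi_0H\to\pi_3\cT\to\pi_{-2}H$ induced by \eqref{fib} is exact. In particular, $\pi_3\cT$ is torsion-free.
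\item[{\rm(ii)}] Let $\theta\colon S^2\to\cP(K)$ be a map based at $(\cA,\omega)$. Then every element of $\pi_2\cT$ extends to a section of $\theta^*\Omega^2\cT$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) We have $\pi_3\cU=\pi_0H$ and $\pi_3\cT'=\pi_{-2}H$. The boundary map $\pi_4\cT'\to\pi_3\cU$ sends $a$ to the obstruction $L_a\omega$ to extending $\omega$ over $S^4$. It vanishes by Proposition~\ref{lie} with $Y$ a point.

(ii) First let $a'\in\pi_2\cT'$ be arbitrary. Let $\theta'$ be the image of $\theta$ in $\pi_2\Sat(K[\eps])$. The obstruction to extending $a'$ over $\theta$ lies in $\pi_3\cT'\subset\pi_3\Sat(K[\eps])$, and up to sign it is the Whitehead product $[\theta',a']$. By the symmetry of this product, it is also the obstruction to extending $\theta'$ to a section of $\Omega^2\Sat(K[\eps])$ over the sphere $a'$. By (S3), $\theta'$ is a unit of $\pi_0H$, and it extends because $L_{a'}\theta'=0$. So $a'$ extends over $\theta$.

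By \eqref{fib}, this says that every element of $\pi_{-3}H$ extends to a section of $\theta^*H$. By periodicity, the same holds for every odd element of $\pi_*H$.

Now let $a\in\pi_2\cT$. Extend its image in $\pi_2\cT'$ to a section $b$ of $\theta^*\Omega^2\cT'$. The obstruction to lifting $b$ to $\theta^*\Omega^2\cT$ lies in $\pi_0\Gamma(S^2;\Omega\cU)$ and equals $L_b\omega$. It vanishes by Proposition~\ref{lie} with $Y=S^2$. At the base point, a lift of $b$ differs from $a$ by an element coming from $\pi_2\cU=\pi_{-1}H$. This element is odd, so it extends over $\theta$. We use that extension to correct the lift.
\end{proof}

\section{Scale invariance}\label{scalesec}

\begin{Construction}\label{ksdef}
The space of $k$-algebra sections of $K[\eps]\to K$ is $\Omega^\infty(\Der_k(K,K)[3])$. It is the infinite loop space of a $\ZZ$-module. A $k$-linear derivation $\xi$ of $K$ of degree $0$ therefore gives a pointed map from the Eilenberg--MacLane space $K(\ZZ,3)$ to this space of sections.

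For $P\in\cP(K)$, base change along these sections gives a map $K(\ZZ,3)\to\cT$. The image of the generator is the \emph{Kodaira--Spencer class} $\ks_\xi(P)\in\pi_3\cT$. We say that $P$ is \emph{scale invariant} if $\ks_\xi(P)=0$ for $\xi=\beta\partial_\beta$.
\end{Construction}

\begin{Theorem}\label{scale}
A scale invariant spin category over $K$ is finite semisimple.
\end{Theorem}

The proof uses two lemmas. Let $k'$ be an algebraic closure of $k((t))$, and put $K'=k'\per$ and $\lambda=e^t$. Let $\sigma$ be the $k'$-linear automorphism of $K'$ with $\sigma(\beta)=\lambda\beta$.

\begin{Lemma}\label{integrate}
Let $P=(\cA,\omega)$ be scale invariant, and let $P'=(\cA',\omega)$ be its base change to $K'$. Then there is an equivalence of spin categories $F\colon\sigma_*P'\simeq P'$.
\end{Lemma}

\begin{proof}
Write $\cA=\Perf(A)$ for a semi-free dg $K$-algebra $(A,d)$. Extend $\xi=\beta\partial_\beta$ to a derivation $\nabla$ of the graded algebra $A$ that vanishes on the free generators. Then $e=[\nabla,d]$ is a cycle of degree $-1$ in $\Der_K(A,A)$.

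The $3$-sphere of sections defined by $\xi$ is represented by $f\mapsto f+\xi(f)\eps\,\mathrm{vol}$, where $\mathrm{vol}$ is the volume form of the $3$-simplex. Base change along it replaces $d$ by $d+\eps\,\mathrm{vol}\cdot e$. So, up to sign, the image of $\ks_\xi(P)$ in $\pi_{-2}H$ is the image of $e$ in the exact sequence
\[
\pi_{-1}A\xrightarrow{\ad}\pi_{-1}\Der_K(A,A)\to\pi_{-2}H.
\]
This image is zero. After adding a $K$-linear derivation to $\nabla$, we therefore have $[\nabla,d]=\ad(b)$ for a cycle $b\in A_{-1}$.

Put $g=\exp(t\nabla)$ and $b_t=\int_0^tg(b)\,dt$. Then $g$ is an automorphism of the graded algebra $A[[t]]$ with $g(\beta)=\lambda\beta$. Differentiating in $t$ shows that $gdg^{-1}=d+\ad(b_t)$. The derivative of $db_t+b_t^2$ is $(d+\ad b_t)(gb)=g(db)=0$, so $db_t+b_t^2=0$.

Let $M$ be $A[[t]]$ with differential $x\mapsto dx+b_tx$. Let $A$ act on the right as usual, and on the left through $g$. Over $k[[t]]\per$, this is a dg bimodule between the base changes of $A$ along $\beta\mapsto\lambda\beta$ and $\beta\mapsto\beta$. It is $t$-complete, and $M/t$ is the diagonal bimodule. Hence $M$ is perfect over $k[[t]]\per$. By smoothness it is a perfect bimodule, and by Nakayama's lemma it is invertible. We obtain an equivalence $F\colon\sigma_*\cA'\simeq\cA'$ with $F(\sigma_*\omega)=c\,\omega$, where $c\in\pi_0H\otimes_kk[[t]]$ and $c(0)=1$.

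It remains to show that $c=1$. Extend $\partial=d/dt$ to $K'$ by $\partial\beta=0$. On $K$ we have $\partial\sigma=\sigma\xi$. So $\ks_\partial(\sigma_*P')$ is the base change of $\ks_\xi(P)$, which is zero. By the equivalence $F$, this class is also $\ks_\partial(\cA',c\,\omega)$. Since $\partial$ is $K$-linear and $(\cA,\omega)$ is defined over $K$, the latter is the image of $c^{-1}\partial c\in\pi_0H\otimes_kk'$. Corollary~\ref{extend}(i) over $k'$ gives $\partial c=0$. Hence $c=1$.
\end{proof}

\begin{Lemma}\label{valuation}
Let $\Lambda\subset k$ be a finitely generated ring. Let $G\subset\Lambda^\times$ be a finitely generated subgroup containing an element $\lambda$ that is transcendental over $\QQ$. Then there is a homomorphism $v\colon G\to\QQ$ with $v(\lambda)=1$ and with the following property. For every sufficiently large prime $p$, there is a homomorphism from $\Lambda$ to a perfect valued field $\kappa$ of characteristic $p$ whose valuation induces $v$.
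\end{Lemma}

\begin{proof}
Choose a smooth connected curve over a number field with a map to $\operatorname{Spec}\Lambda$ along which $\lambda$ is not constant. Choose a zero of $\lambda$ on its smooth compactification, with local parameter $s$. Spread out a neighbourhood of this point. We obtain a smooth $\ZZ$-algebra $\Lambda'$ containing $s$, such that $\Lambda'/s$ is nonzero and \'etale over $\ZZ$. We also obtain a map $\Lambda\to\Lambda'[1/s]$ that sends each element of $G$ to a unit of $\Lambda'$ times a power of $s$.

Let $v$ be the exponent of $s$, rescaled so that $v(\lambda)=1$. For large $p$ there is a maximal ideal containing $p$ and $s$. The local ring of $\Lambda'/p$ at this ideal is a discrete valuation ring with uniformizer $s$. Let $\kappa$ be the perfection of its fraction field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{scale}]
In Steps 1--3 we show that the graded commutative ring $\pi_*H$ is reduced. This property does not change under extensions of algebraically closed fields. By Lemma~\ref{integrate} and (S4), we may therefore assume that $k$ has finite transcendence degree and that $\lambda$ and $F$ are defined over $k$. Note that $\lambda$ is transcendental over $\QQ$.

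\emph{Step 1: weights.} The equivalence $F$ induces a $k$-linear automorphism of the ring $\pi_*H$ with $F(\beta)=\lambda\beta$. Let $\mathfrak n$ be the nilradical of $\pi_*H$. Choose a finite set $\Xi$ of nonzero eigenvectors in $\pi_0H$ and $\pi_1H$ that contains one for each eigenvalue in each of these two degrees. If $\mathfrak n\ne0$, include an eigenvector that lies in $\mathfrak n$.

Choose $\Lambda$ as in Construction~\ref{models} with the following properties:
\begin{itemize}\itemsep=0pt
\item $\cA$ and the elements of $\Xi$ are defined over $B_\Lambda$;
\item $\lambda$ and the eigenvalues are units of $\Lambda$;
\item $\omega$ and the equivalence of spin categories $F$ are defined over $\Lambda\per$;
\item $\pi_*H$ is free over $\Lambda\per$, and each element of $\Xi$ belongs to a basis.
\end{itemize}
Apply Lemma~\ref{valuation} to the group generated by $\lambda$ and the eigenvalues. The \emph{weight} of an eigenvalue $c$ on $\pi_iH$ is $v(c)-i/2$. Multiplication by $\beta$ preserves weights, so the weights form a finite set $\cW\subset\QQ$.

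By (S2), $H$ is dual to $\Hom(\id,S^2)$, which $\omega$ identifies with $H$. The resulting perfect pairing $\pi_iH\otimes\pi_{-i}H\to k$ is $F$-invariant. Hence $\cW=-\cW$.

Choose an odd prime $p>\rk H$ and a field $\kappa$ as in Lemma~\ref{valuation}. Take $p$ so large that $p|w|>|w_1-w_2|$ for all $w,w_1,w_2\in\cW$ with $w\ne0$.

\emph{Step 2: the $p$-fold contraction.} Put $V=\HH_\bullet(\cA_W,S^{-p})$ and $E=\End_{W\per}(V)$. Both carry commuting actions of $C_p$ and $F$. By (S1), multiplication by $\omega^{(p-1)/2}$ identifies $V$ with $H\otimes_\Lambda W$, compatibly with $F$. So the characteristic polynomial of $F$ on $\pi_nE$ splits over $W$. Each root has valuation $n/2+w_1-w_2$ in $\kappa$, for some $w_1,w_2\in\cW$.

Let $x\in\Xi$ have degree $i$, eigenvalue $c$ and weight $w$. It defines a morphism $\Sigma^iS^{-1}\to S^{-1}$. The $p$-th power of this morphism induces a $C_p$-equivariant map $(\Sigma^iW)^{\otimes p}\otimes_WV\to V$. Since $p$ is odd, $(\Sigma^iW)^{\otimes p}$ is $\Sigma^{ip}W$ with the trivial action. We obtain a class
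\[
\St(x)\in\pi_{ip}E^{hC_p}.
\]
By Proposition~\ref{cartier} with $D'=\Sph$, the map it induces on $V^{tC_p}$ is the base change along $\varphi$ of multiplication by $x$ on $H$. Multiplication by $x$ sends $1$ to a basis element, so its base change is nonzero. Hence $\St(x)\ne0$. By naturality, $F\St(x)=\St(cx)=c^p\St(x)$.

\emph{Step 3: positivity.} Filter $\pi_{ip}E^{hC_p}$ by the skeleta of $BC_p$, taking one cell in each dimension. The sections over each skeleton have finitely generated homotopy groups over the complete ring $W$. So there is no $\lim^1$ term, and the filtration is separated. Its $s$-th graded piece is an $F$-equivariant subquotient of $\pi_{ip+s}E$.

Let $s\ge0$ be the filtration degree of $\St(x)$. Then $c^p$ is an eigenvalue of $F$ on a subquotient of $\pi_{ip+s}E$. Its image in $\kappa$ is therefore a root of the characteristic polynomial. Taking valuations gives $p(w+i/2)=(ip+s)/2+w_1-w_2$, that is,
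\begin{equation}\label{key}
pw=s/2+w_1-w_2,\qquad w_1,w_2\in\cW.
\end{equation}
By the choice of $p$, this forces $w\ge0$. Every weight occurs in $\Xi$ and $\cW=-\cW$, so all weights are zero. Then \eqref{key} gives $s=0$. In other words, the underlying non-equivariant map of $\St(x)$ is nonzero for every $x\in\Xi$.

That underlying map is the action of a product of $p$ conjugates of $x$ under powers of $S$. If $x\in\mathfrak n$, the product lies in $\mathfrak n^p=0$. We conclude that $\mathfrak n=0$.

\emph{Step 4: semisimplicity.} We now know that $\pi_*H\cong K^r$. Its idempotents decompose $\cA$ into a product, so we may assume that $\pi_*H=K$. Write $\cA=\Perf(A)$. Let $\Pi$ be the free bimodule $A\otimes_KA$, and let $\mu\colon\Pi\to\id$ be the multiplication, which is nonzero.

By (S2) there is a morphism $\nu\colon\id\to S\Pi S$ such that $\nu\circ\mu$ has nonzero Serre trace. This trace equals the Serre trace of $(S\mu S)\circ\nu\colon\id\to S^2$. So the latter is a nonzero multiple of $\omega$, and it is invertible. Hence $\id$ is a retract of the functor
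\[
S\Pi S=\Hom(S^{-1}A,-)\otimes_KSA.
\]
This functor factors through $\Perf(K)$, where every morphism is a direct sum of an isomorphism and a zero morphism. Consequently every morphism $f$ of $\cA$ admits a morphism $f'$ with $ff'f=f$. Moreover, every object is a summand of a finite sum of shifts of $SA$. The homotopy category of $\cA$ is idempotent-complete with finite-dimensional morphism spaces, so $\cA$ is finite semisimple.
\end{proof}

\section{Cartan's formula}\label{cartansec}

Let $\CC$ be a linear target of dimension $3$. Let $\mathfrak X(R)$ be the space of fully dualizable objects of $\CC(R)$.

\begin{Construction}\label{tau}
For a space $X$, put
\[
\cL(X)=\Map\big(S^1,SO(3)\times X\big)_{hS^1}.
\]
This space parametrizes oriented circles $C$ with a framing of $TC\oplus\mathbf{R}^2$ and a map to $X$. A framed bordism of dimension at most $2$ with a map to $\cL(X)$ carries a circle bundle. The total space is framed and maps to $X$. This defines a symmetric monoidal functor
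\[
\Bord_2^{\mathrm{fr}}(\cL(X))\to\Omega\Bord_3^{\mathrm{fr}}(X).
\]
By Theorem~\ref{CH}, a map $X\to\mathfrak X(R)$ thus gives a family of fully dualizable objects of $\PR_R$ over $\cL(X)$.

The Serre automorphism of a framed point is the loop that rotates its framing once \cite[Section~4.2]{Lu}. So the Serre functor of our family is induced by the loop $SO(2)\subset SO(3)$. Here $SO(3)$ acts on $\cL(X)$ through constant rotations of $TC\oplus\mathbf{R}^2=\mathbf{R}^3$. Fix a null-homotopy of twice this loop in $SO(3)$. It provides an equivalence $\id\simeq S^2$ over all of $\cL(X)$.

On the components where the categories are compactly generated, we have therefore constructed a map $\cL(X)\to\cP(R)$. It is natural in $R$ and in $X\to\mathfrak X(R)$.
\end{Construction}

\begin{Proposition}\label{cartan}
Let $\cX\in\mathfrak X(K)$, and let $C$ be a framed circle such that $Z_\cX(C)$ is compactly generated. Then the spin category $P=Z_\cX(C)$ is scale invariant.
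\end{Proposition}

\begin{proof}
Let $\xi=\beta\partial_\beta$. Base change of $\cX$ along the sections of Construction~\ref{ksdef} gives a map $K(\ZZ,3)\to\mathfrak X(K[\eps])$ whose reduction modulo $\eps$ is constant. Restrict to the components containing $C$. Construction~\ref{tau} gives a commutative square
\[
\begin{array}{ccc}
\cL(K(\ZZ,3))&\longrightarrow&\cP(K[\eps])\\
\downarrow&&\downarrow\\
\cL(*)&\longrightarrow&\cP(K),
\end{array}
\]
compatible with the canonical sections of the vertical maps. On fibres it induces a map of local systems of pointed spaces over $\cL(*)$,
\[
z\colon\ \Map\big(C,K(\ZZ,3)\big)\to\cT.
\]
The source has $\pi_2=H^1(C;\ZZ)$, with generator $\iota$. It has $\pi_3=H^0(C;\ZZ)$, with generator $\ell$. The class $z(\iota)$ plays the role of the contraction. The class $\ell$ is represented by constant maps, so naturality in $R$ gives $z(\ell)=\ks_\xi(P)$.

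Consider the circle bundle $SO(3)\to S^2$, which has Euler number $\pm2$. Map its total space to $SO(3)$, either by a constant map or by the identity. On a fibre these two maps give the two homotopy classes of framings. One of them therefore defines a map $\theta\colon S^2\to\cL(*)$ based at $C$.

A section of $\Omega^2\Map(C,K(\ZZ,3))=\Map(C,S^1)$ over $\theta$ is a map from the total space of the bundle to $S^1$. The obstruction to extending $\iota$ to a section is therefore its transgression, the Euler class $\pm2\ell$. This is Cartan's formula in the present setting. By naturality of the obstruction, the obstruction to extending $z(\iota)$ over $\theta$ is $\pm2\ks_\xi(P)$.

By Corollary~\ref{extend}(ii), the class $z(\iota)$ does extend. So $2\ks_\xi(P)=0$, and Corollary~\ref{extend}(i) gives $\ks_\xi(P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Proposition~\ref{cartan} and Theorem~\ref{scale}, the category $Z_\cX(C)$ is finite semisimple for every framed circle $C$.

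Let $C$ be the boundary of a framed disc. The disc defines a functor $u$ from $K$-modules to $Z_\cX(C)$, and $u$ has a right adjoint in $\PR_K$. So $u(K)$ is compact. Its endomorphism algebra is $Z_\cX(S^2)=\HH^\bullet(\cX)$. Hence $\pi_*\HH^\bullet(\cX)$ is a graded semisimple algebra of finite rank over $K$. It is also graded commutative, so it has no odd part and is isomorphic to $K^r$.

Finally, the Drinfeld centre of a monoidal category $\cX$ is the category $\End(\id_\cX)$ of endomorphisms of the identity bimodule. By duality and adjunction, this is the category of morphisms from the unit to $Z_\cX(C)$ in $\Omega\CC(K)$, for the same circle $C$. In the Morita $3$-category of small categories, it is the category of compact objects of $Z_\cX(C)$.
\end{proof}

\begin{Corollary}\label{RW}
Let $X$ be a smooth projective variety of positive dimension over $k$. No fully dualizable object of a linear target of dimension $3$ assigns $\Perf(X)\otimes_kK$ to a framed circle.
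\end{Corollary}

\begin{proof}
The graded endomorphism algebra of a skyscraper sheaf is an exterior algebra over $K$ on $\dim X$ generators. It is not semisimple.
\end{proof}

\section{Higher dimensions}\label{highersec}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Theorem~\ref{main1} we may assume that $d\ge4$. Write $Z=Z_\cX$ and $N=S^{d-3}$. Embed $N\times D^3$ in the interior of $D^d$ in the standard way, and give $N$ the induced $d$-framing. The functor $\Omega^{d-3}\CC$ is a linear target of dimension $3$. Its object $Z(N)$ is fully dualizable, with field theory $Z(N\times-)$. Theorem~\ref{main1} gives $\pi_*Z(N\times S^2)\cong K^r$.

The manifold $N\times D^3$ with a small ball removed is a bordism from $S^{d-1}$ to $N\times S^2$. The complement of $N\times D^3$ in $D^d$ is a bordism in the other direction. They give maps
\[
\pi_*Z(S^{d-1})\xrightarrow{\ j\ }\pi_*Z(N\times S^2)\xrightarrow{\ q\ }\pi_*Z(S^{d-1}).
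\]
The composite bordism is a cylinder, so $qj=\id$. The map $j$ is unital. It is multiplicative, because two balls in the connected manifold $N\times D^3$ can be moved into a single ball. Thus $\pi_*\HH^\bullet(\cX)$ is a graded $K$-subalgebra of $K^r$, and so it is a product of copies of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Theorem~\ref{main1}, applied to $Z(S^1)$, shows that the Frobenius algebra $\pi_*Z(S^1\times S^2)$ is isomorphic to $K^r$. The result now follows from the argument of \cite{Re}, which we recall.

For a closed connected oriented $4$-manifold $M$, let $[M]\in\pi_0Z(S^3)$ be the value of $Z$ on $M$ with a ball removed. The class $[M]$ determines $Z(M)$, and $[M\#M']=[M][M']$.

Let $q\colon\pi_*Z(S^1\times S^2)\to\pi_*Z(S^3)$ be defined as in the previous proof. It is a ring homomorphism, because two parallel circles in $D^4$ can be moved into disjoint balls. Let $Q$ be $S^1\times S^2$ with a ball removed. Then $h=Z(S^1\times Q)$ is the handle element of the Frobenius algebra $\pi_*Z(S^1\times S^2)\cong K^r$, so $h$ is invertible. Hence
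\[
q(h)=\big[\partial(D^2\times Q)\big]=\big[(S^1\times S^3)\#(S^2\times S^2)\big]
\]
is invertible, and so is $[S^2\times S^2]$.

We may assume that $M$ and $M'$ are connected. By Gompf's theorem \cite{Go}, they become diffeomorphic, preserving orientations, after connected sum with sufficiently many copies of $S^2\times S^2$. Therefore $[M]=[M']$, and $Z(M)=Z(M')$.
\end{proof}

\begin{Remark}
The proof of Theorem~\ref{main3} does not use the value of $Z$ on a point. It applies equally to theories that are extended only down to circles. All three theorems also apply to $\ZZ$-graded theories, that is, to objects of $\CC(k)$, after base change along $k\to K$. In that case $\pi_*\HH^\bullet(\cX)$ is finite-dimensional and reduced, so it is $k^r$ in degree zero.
\end{Remark}

\end{document}
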